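\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks

\title[Relativistic fluids at every order]{On causal and stable frames for relativistic fluids at every order in the gradient expansion}
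\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the gradient expansion of a relativistic viscous fluid, truncated at any order, becomes a causal, stable and well-posed theory after a suitable change of hydrodynamic frame. No fields are added and the order of the equations is not raised. The fluid may carry any number of charges, and its transport coefficients of second and higher order are arbitrary. Well-posedness holds in Sobolev spaces for data of any size, and constant states are nonlinearly stable. We also show that exact solutions of the new equations reproduce the original expansion to the order of the truncation. Causal and stable frames were previously known at first order.
\end{abstract}

\section{Introduction.}

Hydrodynamics describes matter by expanding its conserved currents in gradients of the temperature, the velocity and the chemical potentials. Terms beyond the Navier-Stokes order matter for the quark-gluon plasma, and much work has gone into classifying and computing them \cite{BRSSS,Diles}. Yet a truncated expansion, read as an evolution equation, is usually unacceptable. Already at first order, the theories of Eckart and of Landau and Lifshitz are acausal and unstable \cite{HL}.

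One remedy is to promote the viscous stresses to independent unknowns, as Israel and Stewart did \cite{IS}. Disconzi \cite{D} pursued a different one, following Lichnerowicz. He kept the unknowns of the ideal fluid, but replaced the velocity inside the viscous terms by another variable, the dynamic velocity. By applying wave operators to the equations he reached a system whose characteristic polynomials are products of hyperbolic factors. This gave causality and well-posedness in Gevrey spaces for incompressible irrotational flows.

The choice of variables out of equilibrium is now called a \emph{frame}. Bemfica, Disconzi and Noronha \cite{BDN1,BDN2} and Kovtun \cite{K,HK} showed that first-order hydrodynamics is causal and stable in suitable frames; see also Freist\"uhler and Temple \cite{FT}. The first-order theory is by now well developed. It is locally well-posed \cite{BDN2,SA,Patel}, and nonlinear stability is known for several models \cite{S,FS}. Recently Armas \cite{Armas} constructed linearly stable and causal frames for every equation of state, for fluids with at most one charge.

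Whether this approach survives beyond first order has remained open. The question is raised in the conclusions of \cite{BDN2} and of \cite{BMR}. Existing treatments of the higher-order terms either add fields \cite{BRSSS,NSS} or solve the equations perturbatively, one order at a time \cite{HSSW}. The difficulty is that the terms of highest order determine the characteristics, while physics does not give them a useful sign.

Given an expansion of order $n$, we look for a theory such that: (i) its only unknowns are those of the ideal fluid; (ii) its currents are covariant and contain at most $n$ derivatives; (iii) it differs from the given expansion by a change of frame; (iv) it is causal, well-posed and stable. We shall show that such a theory exists for every $n$. The construction joins the two steps of \cite{D}: \emph{the product of wave operators is placed inside the change of variables.}

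We now make this precise. Let $M=\RR\times\Si$ carry a given smooth metric $g$ of signature $(-+++)$, for which the slices $\{t\}\times\Si$ are space-like Cauchy surfaces. We identify $\Si$ with $\{t=0\}$. Let $\Ga$ be the cone of non-zero causal covectors that are positive on future time-like vectors.

The fluid has four-velocity $u$, temperature $\theta>0$, and $m\geq0$ conserved charges with chemical potentials $\theta\varphi_1,\dots,\theta\varphi_m$. Its pressure $p(\theta,\varphi)$ is a smooth function on an open set. The energy density $\varrho$ and the charge densities $r_a$ are given by $\varrho+p=\theta\,\pa p/\pa\theta$ and $\theta r_a=\pa p/\pa\varphi_a$. We use the variables
\[
\psi=(\beta,\varphi),\qquad \beta_\mu=u_\mu/\theta,
\]
which form a section of $V=T^*M\oplus\RR^m$. A value of $\psi$ with $u$ future-directed and $(\theta,\varphi)$ in the domain of $p$ is called a \emph{state}. The stress-energy tensor and the charge currents are collected in $F^\mu=(T^{\mu\nu},N_a^\mu)$, with values in $V^*$. For the ideal fluid,
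\begin{equation}\label{ideal}
F_0^\mu=\big((\varrho+p)u^\mu u^\nu+pg^{\mu\nu},\ r_au^\mu\big)=\frac{\pa(p\beta^\mu)}{\pa\psi}.
\end{equation}
Hence $E(\xi)=\xi_\mu\,\pa F_0^\mu/\pa\psi$ is a symmetric form on $V$ for each covector $\xi$ \cite{RS}.

An \emph{expression of order $j$} is a finite sum of products and contractions of $g$, $u$, smooth functions of $(\theta,\varphi)$, and factors $\nabla^i\psi$ ($i\geq1$) or $\nabla^{i-2}\mathrm{Riem}$ ($i\geq2$), where in each product the numbers $i$ add up to $j$. The volume form is not used, so parity is respected. The parameter $0<\ep\leq1$ below counts gradients.

\begin{definition}
A \emph{constitutive relation of order $n$} is a sum
\[
F[\psi]=F_0(\psi)+\ep F_1[\psi]+\dots+\ep^nF_n[\psi],
\]
where $F_j$ has order $j$ and $T^{\mu\nu}$ is symmetric. A \emph{change of frame} is a substitution
\begin{equation}\label{frame}
\psi=\chi+\ep\Phi_1[\chi]+\dots+\ep^n\Phi_n[\chi],
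\end{equation}
where $\Phi_j$ has order $j$. It transforms $F$ into the constitutive relation $\widetilde F[\chi]$ obtained by inserting (\ref{frame}) in $F$ and keeping the Taylor polynomial of degree $n$ in $\ep$.
\end{definition}

The system to be studied consists of the $m+4$ conservation laws
\begin{equation}\label{system}
\nabla_\mu\widetilde F^\mu[\chi]=0 .
\end{equation}

\noindent\textbf{Assumptions.} The following hold at every state.

(A1) $E(\tau)$ is positive definite for all $\tau\in\Ga$.

(A2) With $\pi^{\mu\nu}=g^{\mu\nu}+u^\mu u^\nu$, the term $F_1$ is given by
\begin{align*}
T_1^{\mu\nu}&=-\eta\,\pi^{\mu\rho}\pi^{\nu\sigma}(\nabla_\rho u_\sigma+\nabla_\sigma u_\rho)-(\zeta-\tfrac23\eta)\pi^{\mu\nu}\nabla_\rho u^\rho,\\
N_{1,a}^\mu&=-\textstyle\sum_b\kappa_{ab}\,\pi^{\mu\nu}\nabla_\nu\varphi_b,
\end{align*}
where $\eta>0$, $\zeta\geq0$, and $(\kappa_{ab})$ is symmetric and positive definite.
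\smallskip

Condition (A1) says that $\varrho+p>0$, that the fluid is thermodynamically stable, and that sound is slower than light. Condition (A2) is the usual Landau-Lifshitz form of the first-order terms. Nothing is assumed about $F_2,\dots,F_n$.

Initial data for (\ref{system}) are the values of $\pa_t^j\chi$ on $\Si$ for $0\leq j\leq n$. The only restriction is that $\chi|_\Si$ takes values in the set of states. We write
\[
\|\phi(t)\|_{(s)}=\sum_{j=0}^n\|\pa_t^j\phi(t)\|_{H^{s+n-j}}.
\]

\begin{theorem}\label{main}
Let $n\geq1$, and let $F$ be a constitutive relation of order $n$ satisfying (A1) and (A2). There is a change of frame, independent of $(M,g)$ and $\ep$, for which the following hold. Here $s\geq3$ is an integer.

\emph{(a) Hyperbolicity.} System (\ref{system}) is quasi-linear of order $n+1$. Its principal symbol $\ep^nP_{n+1}(\xi)$ is symmetric and depends on $\chi$ but not on its derivatives. For $\tau\in\Ga$ and real $\xi$, the form $P_{n+1}(\tau)$ is positive definite and all roots $\om$ of $\det P_{n+1}(\xi+\om\tau)$ are real.

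\emph{(b) Well-posedness.} For any data with $\pa_t^j\chi|_\Si\in H^{s+n-j}_{loc}$ there is a solution in a neighborhood of $\Si$ in $\{t\geq0\}$, with $\pa_t^j\chi$ locally continuous in time with values in $H^{s+n-j}$. If $\Si$ is compact, the solution exists on some $[0,T]\times\Si$ and depends continuously on the data. It can be continued as long as $\|\chi\|_{(s)}$ stays bounded and $\chi$ stays in a compact set of states.

\emph{(c) Causality.} Suppose that two $C^{n+1}$ solutions are defined near $J^-(x)\cap\{t\geq0\}$ and that their data agree near $J^-(x)\cap\Si$. Then they agree at $x$. In particular, the solution in (b) is unique.

\emph{(d) Stability.} Let $\bar\chi$ be a constant state in Minkowski space, and use any inertial coordinates. Every non-zero solution $ve^{zt+ik\cdot x}$, $k\in\RR^3$, of the system linearized at $\bar\chi$ has $\re z<0$, unless $z=0$ and $k=0$. If $\|\chi(0)-\bar\chi\|_{(s)}$ is small enough, the solution of (\ref{system}) exists for all $t\geq0$, satisfies $\|\chi(t)-\bar\chi\|_{(s)}\leq C\|\chi(0)-\bar\chi\|_{(s)}$, and tends to $\bar\chi$ uniformly as $t\to\infty$.
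\end{theorem}

A change of frame preserves the physical content of $F$ in a formal sense. The next theorem shows that it also does so for exact solutions.

\begin{theorem}\label{accuracy}
Let $\Si$ be compact and let $\psi_0$ be a smooth solution of the Euler equations $\nabla_\mu F_0^\mu=0$ on $[0,T]\times\Si$. Let $\psi_1,\dots,\psi_n$ be smooth and such that $\psi^\ep=\sum_{j=0}^n\ep^j\psi_j$ satisfies $\nabla_\mu F^\mu[\psi^\ep]=O(\ep^{n+1})$. Then, in the frame of Theorem \ref{main} and for all small $\ep$, system (\ref{system}) has a solution $\chi^\ep$ on $[0,T]\times\Si$ with
\[
\sup|\chi^\ep-\psi_0|\leq C\ep,\qquad \sup\big|\widetilde F[\chi^\ep]-F[\psi^\ep]\big|\leq C\ep^{n+1}.
\]
\end{theorem}

The terms $\psi_1,\dots,\psi_n$ always exist, and their values on $\Si$ can be prescribed freely; see section \ref{comparison}.

Some comments on the statements are in order. For $n=1$ they overlap with the works cited above, and our interest is in $n\geq2$. Causality holds however large the gradients are. The metric is prescribed: we do not treat the coupling to Einstein's equations, whose principal part is modified by $T^{\mu\nu}$ when $n\geq2$. We claim no exact entropy inequality. Finally, the frame involves a relaxation time $\ep/\de$, where $\de$ must be small in terms of the transport coefficients, and we do not optimize it.

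Besides \cite{D}, several known ideas enter. Bobylev \cite{Bob} stabilized the non-relativistic Burnett equations by a change of variables. Figueras, Held and Kov\'acs \cite{FHK} used field redefinitions that generate powers of the wave operator to make gravitational effective theories well-posed; see also \cite{GKR}. Their redefinitions in general add terms beyond the order of the truncation, and do not provide damping. Our multiplier is a version of Leray's separating operator \cite{Leray}. Inequality (\ref{SK}) is a form of the Shizuta-Kawashima condition \cite{SK}. The passage from a frequency inequality to an energy inequality is modeled on the theory of dissipative systems \cite{W}. The link between causality and stability for all observers is due to \cite{BDN2,Gav}.

We define the frame in section \ref{new}, and study the symbol of the resulting system in section \ref{char}. Theorems \ref{main} and \ref{accuracy} are proved in sections \ref{proof} and \ref{comparison}. The appendix records two standard facts.
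\smallskip

\noindent\textbf{Convention.} For a polynomial $P$, we denote by $P_j$ its homogeneous part of degree $j$ and by $[P]_{\leq j}$ its truncation at degree $j$. The letters $\al,\ga$ are space-time multi-indices, $I$ is a spatial one, and $\la\xi\ra=(1+|\xi|^2)^{1/2}$. The positive constants $c$ and $C$ may change from line to line.

\section{A change of frame.}\label{new}

\subsection{The symbol of a constitutive relation.}
The expression $\nabla_\mu F_j^\mu$ has order $j+1$. A term in it that contains a derivative of $\psi$ of order $j+1$ therefore has no other differentiated factor. In local coordinates this gives
\begin{equation}\label{structure}
\nabla_\mu F^\mu[\psi]=\ep^{-1}\!\!\sum_{1\leq|\al|\leq n+1}\!\!a_\al(x,\psi)(\ep\pa)^\al\psi+\sum_{j=0}^n\ep^jG_j(x,\psi,\dots,\pa^j\psi).
\end{equation}
In inertial coordinates on Minkowski space, each term of each $G_j$ has at least two differentiated factors. We call $\sum_\al a_\al\xi^\al$ the \emph{symbol} of $F$ at the given state. It is the symbol of the flat equations, with $\ep=1$, linearized at that constant state. Under (A2) it has the form
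\[
P^F=E-B+Q_3+\dots+Q_{n+1},
\]
where $B$ is quadratic and $Q_j$ is homogeneous of degree $j$.

Fix a state and an orthonormal basis in which the fluid is at rest. Write $\xi=(\om,k)$ and $\tau_0=(1,0)$. We use $E(\tau_0)$ as the inner product of $V$, so that forms become matrices and $E(\xi)=\om+A(k)$. The group $O(3)$ acts on $V=V_0\oplus\RR^3$, where $V_0$ contains the scalar variations $(\dot\beta_0,\dot\varphi)$ and $\RR^3$ the spatial variations $b=(\dot\beta_i)$. The polynomial $P^F$ is equivariant under this action. For $v=(\dot\beta_0,\dot\varphi,b)$, (\ref{ideal}) and (A2) give
\begin{align*}
\la A(k)v,v\ra&=2\theta\,(k\cdot b)\big((\varrho+p)\dot\beta_0+r\cdot\dot\varphi\big),\\
\la B(k)v,v\ra&=\theta\eta|k|^2|b|^2+\theta(\zeta+\tfrac13\eta)(k\cdot b)^2+|k|^2\textstyle\sum_{a,a'}\kappa_{aa'}\dot\varphi_a\dot\varphi_{a'} .
\end{align*}
Thus, in an orthonormal basis of $V$ adapted to the splitting,
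\begin{equation}\label{A}
A(k)=c_s(ek^T+ke^T),
\end{equation}
where $e\in V_0$ is a unit vector and $c_s>0$ is the speed of sound. Let $W\subset V_0$ be the orthogonal complement of $e$, and let $\Pi$ be the orthogonal projection of $V$ onto $W$. Then $A\Pi=\Pi A=0$.

For $k\neq0$, the kernel of $B(k)$ is the $\dot\beta_0$-axis. This axis is not contained in $W$, because $\varrho+p>0$. We draw two conclusions. First, $\Pi B(k)\Pi=|k|^2B_W$ with $B_W$ invertible on $W$. Second, for real $\xi$,
\begin{equation}\label{SK}
|E(\xi)v|^2+\la B(k)v,v\ra\geq c|\xi|^2|v|^2 .
\end{equation}
Indeed, if $k\neq0$ and $v\neq0$ lies in the kernel of $B(k)$, then $E(\xi)v$ has the non-zero spatial part $c_s\la v,e\ra k$. If $k=0$, then $E(\xi)=\om$. Homogeneity and compactness give (\ref{SK}).

\subsection{The new variables.}
Let $L=1+L_1+\dots+L_n$ be a real equivariant matrix polynomial whose coefficients are smooth in $(\theta,\varphi)$. By equivariance, the coefficients of $L_j$ are the rest-frame components of a tensor built from $g$, $u$ and functions of $(\theta,\varphi)$. Contracting this tensor, evaluated at $\chi$, with $\nabla^j\chi$ defines an expression $\Phi_j[\chi]$ of order $j$. The symbol of the resulting $\widetilde F$ is
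\[
P=[P^FL]_{\leq n+1}.
\]
It remains to choose $L$.

Let $l=\lfloor n/2\rfloor$, fix speeds $0<c_1<\dots<c_l<1$, and set
\begin{equation}\label{h}
h(\om,k)=\om^{n-2l}\prod_{j=1}^l(\om^2-c_j^2\,k\cdot k),\qquad q(\xi)=h(\tau_0+\xi).
\end{equation}
So $q(\pa)$ is a product of damped wave operators, with one damped transport operator when $n$ is odd. We have $q(0)=1$, and $q-h$ has degree $n-1$ with leading part $h'=\pa_\om h$.

For parameters $K\geq1$ and $0<\de\leq1$, we take
\begin{equation}\label{L}
L(\xi)=\widehat L(\xi/\de),\qquad \widehat L=q-K\de\,E\,(q-h)+\de Y+\de^2Z .
\end{equation}
The corrections $Y$ and $Z$ are homogeneous of degrees $n-1$ and $n$, and are chosen below. Put $Q=\sum_{j\geq3}\de^{j-3}Q_j$. Then $\de^{-1}P^F(\de\xi)=E-\de B+\de^2Q$. Multiplying by $\widehat L$ and truncating, we find $P(\xi)=\de\widehat P(\xi/\de)$, where
\begin{equation}\label{Phat}
\widehat P=Eq-\de(KE^2+B)(q-h)+\de EY+\de^2R
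\end{equation}
and
\[
R=R^0-BY+EZ,\qquad R^0=\big[Qq+K(B-\de Q)E\,(q-h)\big]_{\leq n+1}.
\]
The higher transport coefficients appear only in $Y$ and $R$. The purpose of $Y$ and $Z$ is to make the leading part of $R$ symmetric.

\begin{lemma}\label{sym}
One can choose equivariant $Y$ and $Z$, smooth in the state and polynomial in $K$ and $\de$, such that $R_{n+1}$ is symmetric. Moreover, $Y$ is independent of $K$, and $Y=0$ if $n\leq2$.
\end{lemma}

\begin{proof}
The matrix $\Pi R^0_{n+1}(0,k)\Pi$ is an $O(3)$-invariant polynomial in $k$. It therefore equals $|k|^{n+1}H$, where $H$ is an endomorphism of $W$. We have $H=0$ if $n$ is even, and also if $n=1$, since then $R^0=0$. Because $E(0,k)\Pi=0$, the matrix $H$ does not depend on $K$. Set
\[
Y=|k|^{n-1}B_W^{-1}H\Pi,\qquad X=R^0_{n+1}-BY .
\]
Then $Y$ is a polynomial and $\Pi X(0,k)\Pi=0$.

Write $X=\sum_j\om^jX^{(j)}(k)$. Since $\om^j-(-A)^j$ is divisible by $E=\om+A$, we have
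\[
X=EX'+X'',\qquad X''(k)=\sum_j(-A(k))^jX^{(j)}(k),
\]
with $X'$ an equivariant polynomial. From $\Pi A=0$ we get $\Pi X''\Pi=0$. We take $Z=-X'+Z'$ with $Z'(k)$ symmetric. Then $R_{n+1}=X''+(\om+A)Z'$, which is symmetric exactly when
\begin{equation}\label{comm}
[A,Z']=(X'')^T-X''.
\end{equation}

The right-hand side of (\ref{comm}) is antisymmetric, equivariant, and homogeneous of degree $n+1$. Its $\RR^3\times\RR^3$ block vanishes, since an equivariant block is a combination of $1$ and $kk^T$. Write $a\wedge a'=aa'^T-a'a^T$ and $a\odot a'=aa'^T+a'a^T$. If $n$ is even, the right-hand side is $|k|^n\,k\wedge f$ with $f\in V_0$. If $n$ is odd, it is $|k|^{n+1}$ times an antisymmetric matrix on $V_0$ with vanishing $W\times W$ block, hence $|k|^{n+1}e\wedge w$ with $w\in W$. Now (\ref{A}) gives, for $w\in W$,
\[
[A,e\odot e]=2c_s\,k\wedge e,\quad [A,e\odot w]=c_s\,k\wedge w,\quad [A,k\odot w]=c_s|k|^2e\wedge w .
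\]
We solve (\ref{comm}) with $|k|^n$ times a combination of $e\odot e$ and $e\odot w$ when $n$ is even, and with $c_s^{-1}|k|^{n-1}k\odot w$ when $n$ is odd. These are polynomials of degree $n$ and depend linearly on $X$.
\end{proof}

\section{Characteristics and damping.}\label{char}

\subsection{The choice of parameters.}
We shall test the equations against the scalar multiplier
\[
\ell(\xi)=q(\xi/\de),
\]
which satisfies $\ell(0)=1$ and has leading part $\de^{-n}h$. From now on $v$ may be complex, and $\la\cdot,\cdot\ra$ is Hermitian and linear in its first argument.

\begin{proposition}\label{key}
There are smooth functions $K(\theta,\varphi)$ and $\de(\theta,\varphi)$ such that, at every state, $P_1=E$ and $P_{n+1}$ are symmetric and
\begin{gather}
P_{n+1}(\tau)>0\quad\text{for }\tau\in\Ga,\label{P1}\\
-h'(\xi)P_{n+1}(\xi)>0\quad\text{for real }\xi\neq0\text{ with }h(\xi)=0,\label{P2}\\
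\re\la P(i\xi)v,\ell(i\xi)v\ra\geq c|\xi|^2\la\xi\ra^{2n-2}|v|^2\quad\text{for real }\xi.\label{P3}
\end{gather}
\end{proposition}

\begin{proof}
It suffices to prove the corresponding statements for $\widehat P$ and $q$. We first work on a compact set of values of $(\theta,\varphi)$. Constants are uniform on that set and independent of $\de$, and only $C_K$ depends on $K$.

For real $\xi$ we can write $h(\xi)=\prod_{j=1}^ny_j$, where $y_j=\om-v_j|k|$ and the $v_j$ are the $n$ distinct numbers $\pm c_1,\dots,\pm c_l$ and, for odd $n$, zero. Then $h(i\xi)=\prod_j iy_j$ and $q(i\xi)=\prod_j(1+iy_j)$. At $i\xi$ we therefore have
\begin{equation}\label{positive}
2\re\big[(q-h)\bar q\big]\geq|q|^2-|h|^2=\prod_j(1+y_j^2)-\prod_jy_j^2\geq c\la\xi\ra^{2n-2}.
\end{equation}
For the last step, note that the difference is at least $1$ and at least $\sum_j\prod_{i\neq j}y_i^2$. This sum is homogeneous of degree $2n-2$. It is positive for $\xi\neq0$, because at most one $y_j$ vanishes.

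We now estimate the contribution of each term of (\ref{Phat}) to the quantity $\re\la\widehat P(i\xi)v,q(i\xi)v\ra$. Below, $E$ and $B$ are evaluated at the real covector $\xi$.

The first term gives $\re\big(i|q|^2\la Ev,v\ra\big)=0$.

By (\ref{positive}) and (\ref{SK}), the second term gives
\[
\de\big(K|Ev|^2+\la Bv,v\ra\big)\re\big[(q-h)\bar q\big]\geq c\,\de\la\xi\ra^{2n-2}\big((K-1)|Ev|^2+|\xi|^2|v|^2\big).
\]

The third term vanishes unless $n\geq3$. Since $E$ is symmetric, it is bounded by
\[
C\de\la\xi\ra^n|\xi|^{n-1}|v||Ev|\leq C\de\la\xi\ra^{2n-2}|\xi||v||Ev| .
\]
Here $C$ is independent of $K$, by Lemma \ref{sym}.

The fourth term gives $\de^2$ times a polynomial in $\xi$ with terms of degrees between $2$ and $2n+1$. Its part of degree $2n+1$ is $\re\big(ih(\xi)\la R_{n+1}(\xi)v,v\ra\big)$, which is zero because $R_{n+1}$ is symmetric. So this term is bounded by $C_K\de^2|\xi|^2\la\xi\ra^{2n-2}|v|^2$.

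For $K$ large, the second term absorbs the third. For $\de$ small in terms of $K$, it also absorbs the fourth. This proves (\ref{P3}).

The leading part of (\ref{Phat}) is the symmetric matrix
\[
\widehat P_{n+1}=Eh-\de(KE^2+B)h'+\de^2R_{n+1}.
\]
On the compact set of unit covectors in $\Ga$ we have $h>0$ and, by (A1), $E>0$. This gives (\ref{P1}) for small $\de$. On the unit covectors with $h=0$ we have $h'\neq0$ and $-h'\widehat P_{n+1}=\de h'^2(KE^2+B)+O(\de^2)$. With (\ref{SK}), this gives (\ref{P2}) for small $\de$.

The conditions imposed are a locally bounded lower bound on $K$ and, once $K$ is chosen, a locally uniform positive upper bound on $\de$. A partition of unity yields smooth functions that satisfy them everywhere. Derivatives of $K$ and $\de$ contribute only to the terms $G_j$ in (\ref{structure}), so they do not affect the symbol.
\end{proof}

This fixes the frame. In what follows, $a_\al$ and $G_j$ refer to (\ref{structure}) for $\widetilde F$.

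\subsection{Characteristics.}
Fix a state and $\tau\in\Ga$. Choose linear coordinates $(t,x)$ on the tangent space with $dt=\tau$. From now on $(\om,k)$ are the variables dual to these coordinates. We also fix any basis of $V$, and the dual basis of $V^*$. Proposition \ref{key} concerns forms, so it holds in this basis with the standard Hermitian product.

The covector $\tau$ is time-like for each quadratic factor of (\ref{h}), and the linear factor does not vanish on it. The real zero sets of different factors meet only at the origin. Hence, for $k\neq0$, the polynomial $\om\mapsto h(\om,k)$ has $n$ simple real roots $\om_j(k)$. It follows that the derivative $\pa_\tau h$ does not vanish on $\{h=0\}\setminus\{0\}$. Since $\Ga$ is connected, it has there the same sign as $h'=\pa_{\tau_0}h$.

Let $h_j=h/(\om-\om_j)$. Partial fractions give, for $k\neq0$,
\begin{equation}\label{partial}
P_{n+1}(\om,k)=(a\om+a')h-\sum_{j=1}^nS_jh_j,
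\end{equation}
where $a'(k)$ is symmetric and, by (\ref{P1}) and (\ref{P2}),
\[
a=\frac{P_{n+1}(\tau)}{h(\tau)}>0,\qquad S_j(k)=-\frac{P_{n+1}(\om_j,k)}{\pa_\tau h(\om_j,k)}>0 .
\]
For non-real $\om$ and $v\neq0$, the imaginary part of $\la P_{n+1}v,v\ra/h$ is thus a positive multiple of $\operatorname{Im}\om$. So $\det P_{n+1}(\om,k)$ has only real roots. With (\ref{structure}) and (\ref{P1}), this proves Theorem \ref{main}(a).

Formula (\ref{partial}) also provides an energy. For a function $\phi(t)$, write $\pa=(d/dt,ik)$ and
\[
|\phi|_n^2=\sum_{|\al|\leq n}|\pa^\al\phi|^2,\qquad |\phi|_*^2=\sum_{1\leq|\al|\leq n}|\pa^\al\phi|^2 .
\]
With $D=-i\,d/dt$, let $\phi_0=h(D,k)\phi$ and $\phi_j=h_j(D,k)\phi$, so that $\phi_0=(D-\om_j)\phi_j$. Then
\begin{equation}\label{energy}
\re\la P_{n+1}(\pa)\phi,h(\pa)\phi\ra=\re\Big\la i(aD+a')\phi_0-i\sum_jS_j\phi_j,\ \phi_0\Big\ra=\frac{d\cE}{dt},
\end{equation}
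where
\[
\cE=\tfrac12\la a\phi_0,\phi_0\ra+\tfrac12\sum_j\la S_j\phi_j,\phi_j\ra .
\]
The polynomials $h,h_1,\dots,h_n$ form a basis of the polynomials in $\om$ of degree at most $n$. By homogeneity and compactness, $\cE\geq c|\phi|_n^2$ for $|k|\geq1$.

\subsection{Damping.}

\begin{lemma}\label{stable}
Let $k$ be real and $\re z\geq0$. Then $(P+\ell)(z,ik)$ is invertible. So is $P(z,ik)$, unless $z=0$ and $k=0$.
\end{lemma}

\begin{proof}
We have $\ell(z,ik)=h(\tau'+i\xi')$ with $\xi'$ real and $\tau'=\tau_0+(\re z)\tau/\de\in\Ga$. This is not zero, since $h$ has only real roots in the direction $\tau'$. So for $v\neq0$ the rational function
\[
f(z)=\la P(z,ik)v,v\ra/\ell(z,ik)
\]
has no pole in $\re z\geq0$. With $a_v=\de^n\la av,v\ra>0$, the function $f(z)-a_vz$ is bounded there. Its real part is non-negative on the imaginary axis, by (\ref{P3}). The maximum principle gives $\re f(z)\geq a_v\re z$. Hence $\re(f+|v|^2)>0$ on the closed half-plane, and $\re f>0$ in its interior. On the axis, (\ref{P3}) gives $\re f>0$ unless $z=0$ and $k=0$.
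\end{proof}

The next inequality is the basis of all the nonlinear results.

\begin{proposition}\label{slab}
Let $\cQ=\re\la P(\pa)\phi,\ell(\pa)\phi\ra$. There are constants $c$ and $C$ such that, for all $k\in\RR^3$, $T>0$ and $\phi\in H^{n+1}(0,T)$,
\[
c|\phi(T)|_n^2+c\int_0^T|\phi|_*^2\,dt\leq C|\phi(0)|_n^2+\int_0^T\cQ\,dt .
\]
\end{proposition}

\begin{proof}
By (\ref{P3}) and Plancherel's theorem, there is $c_0>0$ such that every extension of $\phi$ to $H^{n+1}(\RR)$ satisfies $\int_\RR(\cQ-c_0|\phi|_*^2)\,dt\geq0$. It is therefore enough to find an extension with
\begin{equation}\label{ext}
\int_{-\infty}^0\cQ\,dt\leq C|\phi(0)|_n^2,\qquad\int_T^\infty(\cQ-c_0|\phi|_*^2)\,dt\leq-c|\phi(T)|_n^2 .
\end{equation}

For $t<0$, take $e^{\la k\ra t}$ times the polynomial of degree $n$ that matches the first $n$ derivatives of $\phi$, and its value, at $0$. Then
\[
|\pa^\al\phi(t)|\leq C\la k\ra^{|\al|-n}e^{-\la k\ra|t|/2}|\phi(0)|_n\qquad(|\al|\leq n+1).
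\]
Since $\cQ$ contains at most $2n+1$ derivatives in total, the first inequality in (\ref{ext}) follows.

For $t>T$ and $|k|\geq k_0$, use the same construction with $e^{-\la k\ra(t-T)}$. By (\ref{energy}), the terms of $\cQ$ with $2n+1$ derivatives integrate to $-\de^{-n}\cE(T)$. The other terms integrate to at most $C\la k\ra^{-1}|\phi(T)|_n^2$. For $k_0$ large, this gives the second inequality.

For $t>T$ and $|k|\leq k_0$, continue $\phi$ as a solution of the ordinary differential equation $(P+\ell)(\pa)\phi=0$. Its leading coefficient $P_{n+1}(\tau)$ is invertible, and its solutions decay exponentially by Lemma \ref{stable}. Since $\ell(0)=1$,
\[
\cQ-c_0|\phi|_*^2=-|\ell(\pa)\phi|^2-c_0|\phi|_*^2\leq-c|\phi|_n^2 .
\]
The coefficients of the equation are bounded for $|k|\leq k_0$. Hence $|\phi(t)|_n\geq c|\phi(T)|_n$ on $[T,T+1]$, and the second inequality follows again.
\end{proof}

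\section{Proof of Theorem \ref{main}.}\label{proof}

\subsection{Variable coefficients.}
Keep the state and the coordinates of the previous section, and write $P=\sum\bar a_\al\xi^\al$. On $[0,T]\times\RR^3$ consider
\[
\cL=\ep^{-1}\sum_{1\leq|\al|\leq n+1}\big(\bar a_\al+d_\al(t,x)\big)(\ep\pa)^\al,
\]
where the real matrices $d_\al$ are Lipschitz, and are symmetric for $|\al|=1$ and $|\al|=n+1$. We keep track of $\ep$ for use in section \ref{comparison}. With $\|\cdot\|$ the norm of $L^2(\RR^3)$, set
\[
\cX^2=\sum_{|\al|\leq n}\|(\ep\pa)^\al\phi\|^2,\qquad\cD^2=\ep^{-1}\sum_{1\leq|\al|\leq n}\|(\ep\pa)^\al\phi\|^2 .
\]
Let $\cX_s$, $\cD_s$ and $\|\phi\|_{s,\ep}$ be the sums over $|I|\leq s$ of $\cX$, $\cD$ and $\|\cdot\|$ applied to $(\ep\pa_x)^I\phi$. We derive estimates for smooth real $\phi$. They extend to the regularity in which we use them by Friedrichs' mollification lemma.

\begin{lemma}\label{basic}
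There are $d_*>0$ and $C$, independent of $\ep$ and $T$, such that if all $|d_\al|\leq d_*$, then
\begin{align}
\cX(T)^2+\int_0^T\cD^2dt\leq{}&C\cX(0)^2+C\int_0^T\|\pa d\|_{L^\infty}\,\ep^{1/2}\cD\cX\,dt\notag\\
&+C\Big|\iint\la\cL\phi,\ell(\ep\pa)\phi\ra\Big|+C\Big|\iint\sum_{|\al|=1}\la d_\al\pa^\al\phi,\phi\ra\Big|.\label{fine}
\end{align}
If moreover $s\geq3$ and $\|\pa d(t)\|_{H^{s-1}}\leq\Lambda$, then
\begin{equation}\label{rough}
\cX_s(T)\leq Ce^{C_\Lambda T}\Big(\cX_s(0)+C_\Lambda\int_0^T\|\cL\phi\|_{s,\ep}\,dt\Big).
\end{equation}
Estimate (\ref{rough}) also holds for $s=0$, assuming only $\|\pa d\|_{L^\infty}\leq\Lambda$.
\end{lemma}

\begin{proof}
For $d=0$, estimate (\ref{fine}) is Proposition \ref{slab}, integrated over $k$ and rescaled by $\ep$. In general we must also bound the integrals of
\[
\ep^{-1}\la d_\al(\ep\pa)^\al\phi,(\ep\pa)^\ga\phi\ra,\qquad1\leq|\al|\leq n+1,\quad|\ga|\leq n .
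\]
The case $|\al|=1$, $\ga=0$ is the last term of (\ref{fine}).

If $2\leq|\al|+|\ga|\leq2n$, then after at most one integration by parts both factors carry between $1$ and $n$ derivatives.

If $|\al|=n+1$ and $|\ga|=n$, we integrate by parts $2n+1$ times. We alternately move a derivative of $\pa^\al$ to the right and a derivative of $\pa^\ga$ to the left. This exchanges $\al$ and $\ga$ and changes the sign. Since $d_\al$ is symmetric, twice the integral equals the sum of the boundary terms and of the terms containing $\pa d_\al$. In all of these, both factors carry $n$ derivatives.

In both cases the integral is bounded by
\[
Cd_*\Big(\cX(0)^2+\cX(T)^2+\int_0^T\cD^2dt\Big)+C\int_0^T\|\pa d\|_{L^\infty}\,\ep^{1/2}\cD\cX\,dt .
\]
For small $d_*$ we obtain (\ref{fine}).

By symmetry and one integration by parts, the last term of (\ref{fine}) is at most
\begin{equation}\label{first}
C\|d\|_{L^\infty}\big(\|\phi(0)\|^2+\|\phi(T)\|^2\big)+C\int_0^T\|\pa d\|_{L^\infty}\|\phi\|^2dt .
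\end{equation}
Since $\ep^{1/2}\cD\leq\cX$, Gronwall's inequality gives (\ref{rough}) for $s=0$.

For $s\geq3$, we apply that case to $(\ep\pa_x)^I\phi$ with $|I|\leq s$. The product estimate (\ref{product}), with index $s-1$, gives
\begin{equation}\label{commutator}
\big\|[(\ep\pa_x)^I,\cL]\phi\big\|\leq C\|\pa_xd\|_{H^{s-1}}\sum_{1\leq|\al|\leq n+1}\|(\ep\pa)^\al\phi\|_{s-1,\ep}.
\end{equation}
Every term in the sum is bounded by $C\cX_s$, except the one with $n+1$ time derivatives. The coefficient of that derivative in $\cL$ is invertible for small $d_*$. Solving for it bounds this term by $C_\Lambda(\cX_s+\|\cL\phi\|_{s-1,\ep})$. Gronwall's inequality completes the proof.
\end{proof}

For the rest of this section we take $\ep=1$, as we may after rescaling the coordinates. Then $\cX_s$ is equivalent to $\|\phi\|_{(s)}$.

\subsection{Causality.}
Let $\chi$ and $\chi'$ be $C^{n+1}$ solutions. We first prove a local statement. \emph{If their derivatives of order at most $n$ agree on a space-like hypersurface $S$ near a point $y$, then they agree near $y$ on the future side of $S$.}

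Choose coordinates centered at $y$ in which that side is $\{t\geq|x|^2\}$, and freeze the symbol at $y$ and $\chi(y)$. Near $y$, the operator $\cL$ with coefficients $a_\al(\cdot,\chi)$ satisfies the hypotheses of Lemma \ref{basic}. We extend it to $\RR^4$ by cutting off $d_\al$. By (\ref{structure}), the difference $\phi=\chi-\chi'$ satisfies $|\cL\phi|\leq C\sum_{|\al|\leq n}|\pa^\al\phi|$ near $y$. Extend $\phi$ by zero to $t<|x|^2$. For small $t_0$, the extension belongs to $H^{n+1}((0,t_0)\times\RR^3)$ and has zero data. By (\ref{rough}) with $s=0$ and Gronwall's inequality, it vanishes. This proves the local statement.

Now assume the hypotheses of (c), and let $\cS$ be the support of $\chi-\chi'$ in $\{t\geq0\}$. Suppose that $x\in\cS$. Let $y$ minimize $t$ on the compact set $\cS\cap J^-(x)$. The local statement, applied to $\Si$, shows that $t(y)>0$.

Choose $\sigma>0$ small, and then a point $y^+$ in the chronological future of $y$ and close to it. The compact cone $J^-(y^+)\cap\{t\geq t(y)-\sigma\}$ then lies in a normal neighborhood of $y^+$. Its base misses $\cS$, because the base of the corresponding cone with vertex $y$ does. Let $y'$ maximize the Lorentzian distance to $y^+$ among the points of $\cS$ in this cone. The maximum is positive, so $y'$ is an interior point. The level set of the distance through $y'$ is smooth and space-like, and $\chi=\chi'$ on its past side near $y'$. The local statement gives $y'\notin\cS$, a contradiction. This proves (c).

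\subsection{Existence.}
Fix $x_0\in\Si$, and freeze the symbol at $x_0$ and $\bar\chi=\chi(x_0)$. Multiply $a_\al-\bar a_\al$ and $G_j$ by a cut-off function of $(t,x,\chi)$ that equals $1$ near $(x_0,\bar\chi)$, and cut off the data of $\phi=\chi-\bar\chi$. We obtain on $\RR^{1+3}$ a system
\begin{equation}\label{cut}
\cL(\phi)\phi=G(t,x,\phi,\dots,\pa^n\phi),
\end{equation}
which agrees with (\ref{system}) near $x_0$, and for which $|d_\al|\leq d_*$ whatever $\phi$ is.

The linear problem $\cL\phi=f$ with smooth coefficients is solvable. Indeed, the positivity of $a$ and $S_j$ in (\ref{partial}) is an open condition. After decreasing $d_*$, it therefore holds for the principal symbol of $\cL$ at every $(t,x)$, with the same frozen $h$. Write the equation as a first-order system for $(\la D_x\ra^{n-j}\pa_t^j\phi)_{0\leq j\leq n}$. By (\ref{energy}), the form $\cE$ is a smooth symmetrizer of this system, so Theorem \ref{linear} applies.

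For smooth data, define iterates by $\cL(\phi^{(i)})\phi^{(i+1)}=G[\phi^{(i)}]$. Since $H^s$ is an algebra and $G$ contains at most $n$ derivatives, $\|G[\phi]\|_{H^s}$ and $\|\pa d\|_{H^{s-1}}$ are bounded in terms of $\cX_s$. By (\ref{rough}), the iterates are bounded in $\cX_s$ on an interval that depends only on $\cX_s(0)$. Their derivatives of order $n+1$ are then bounded in $H^{s-1}\subset L^\infty$. Hence (\ref{rough}) with $s=0$ shows that they contract in $\cX$ on a possibly shorter interval. The limit solves (\ref{cut}). Data of finite regularity, continuity in time, and continuous dependence follow from these two estimates by the usual regularization of the data \cite{BS,Majda}.

These solutions are $C^{n+1}$. By (c), their restrictions to the domains of dependence of small balls of $\Si$ agree on overlaps, and so define a solution near $\Si$.

Suppose that $\Si$ is compact, that the data are bounded in $\|\cdot\|_{(s)}$, and that $\chi$ takes values in a compact set of states. Then $\chi$ is bounded in $C^1$, so finitely many choices of frozen symbol and cut-off serve for all such data. The time of existence is therefore uniform, also as the initial slice varies in a compact interval. This gives the continuation criterion and proves (b).

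\subsection{Stability.}
The statement on plane waves is Lemma \ref{stable}, since $dt\in\Ga$ for every inertial observer.

For the nonlinear statement, freeze the symbol at $\bar\chi$ and put $\phi=\chi-\bar\chi$. The system has the form (\ref{cut}) on all of $\RR^3$, with $d_\al=a_\al(\chi)-a_\al(\bar\chi)$. The preceding argument solves it as long as $\cX_s$ is small. Each term of $G$ now has at least two differentiated factors. While $\cX_s$ is small we therefore have
\[
|d|\leq C\cX_s,\qquad\|\pa d\|_{H^{s-1}}\leq C\cD_s,\qquad\|G\|_{H^s}\leq C\cD_s^2 .
\]
Solving the equation for $\pa_t^{n+1}\phi$ gives $\|\pa^\al\phi\|_{H^{s-1}}\leq C\cD_s$ for $1\leq|\al|\leq n+1$. By (\ref{commutator}), it follows that $\|\cL\pa_x^I\phi\|\leq C\cD_s^2$ for $|I|\leq s$.

Apply (\ref{fine}) to $\pa_x^I\phi$, and let $\cX^*=\sup_{[0,T]}\cX_s$. The second and third terms on the right are at most $C\cX^*\int_0^T\cD_s^2dt$. If $|I|\geq1$, then $\|\pa_x^I\phi\|\leq\cD_s$, and (\ref{first}) bounds the last term by
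\[
C(\cX^*)^3+C\cX^*\int_0^T\cD_s^2dt .
\]
For $I=0$ we use (\ref{ideal}). Let $\Theta^\mu(\phi)$ be the potential $p\beta^\mu$ at $\bar\chi+\phi$, minus its Taylor polynomial of degree two in $\phi$. The coefficient $d_\al$ of $\pa_\mu$ is the Hessian of $\Theta^\mu$. Hence
\[
\sum_{|\al|=1}\la d_\al\pa^\al\phi,\phi\ra=\pa_\mu\Big(\phi\cdot\frac{\pa\Theta^\mu}{\pa\phi}-\Theta^\mu\Big).
\]
The expression in parentheses is $O(|\phi|^3)$, so the integral is at most $C(\cX^*)^3$.

Summing over $I$, we arrive at
\[
(\cX^*)^2+\int_0^T\cD_s^2dt\leq C\cX_s(0)^2+C\cX^*\Big((\cX^*)^2+\int_0^T\cD_s^2dt\Big),
\]
with $C$ independent of $T$. For small data, a continuity argument shows that the solution is global and that the left-hand side is at most $C\cX_s(0)^2$ for all $T$.

In particular, $\|\pa_x\phi\|^2$ is integrable in time and has a bounded derivative, so it tends to zero. The inequality $\|\phi\|_{L^\infty}^2\leq C\|\pa_x\phi\|\,\|\pa_x^2\phi\|$ gives uniform convergence. The proof of Theorem \ref{main} is complete. \qed

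\section{Comparison with the formal expansion.}\label{comparison}

We now prove Theorem \ref{accuracy}. Insert a power series $\sum_j\ep^j\psi_j$ into the conservation laws of any constitutive relation. The coefficient of $\ep^j$, for $j\geq1$, is the equation
\begin{equation}\label{Hilbert}
\nabla_\mu\Big(\frac{\pa F_0^\mu}{\pa\psi}(\psi_0)\,\psi_j\Big)=\text{an expression in }\psi_0,\dots,\psi_{j-1}.
\end{equation}
By (A1) this is a linear symmetric hyperbolic system. It has a smooth solution on $[0,T]\times\Si$ for any smooth data. This justifies the remark made after the theorem.

Solve (\ref{frame}), with $\psi=\psi^\ep$, recursively in powers of $\ep$. We obtain $\chi_0=\psi_0$ and smooth $\chi_1,\dots,\chi_n$. By the definition of $\widetilde F$,
\[
\widetilde F\Big[\sum_{j=0}^n\ep^j\chi_j\Big]=F[\psi^\ep]+O(\ep^{n+1}),
\]
together with all derivatives. So $\chi_1,\dots,\chi_n$ solve the equations (\ref{Hilbert}) for $\widetilde F$. Solve four more of these equations and put $\chi^{app}=\sum_{j=0}^{n+4}\ep^j\chi_j$. Then, again with all derivatives,
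\begin{equation}\label{app}
\nabla_\mu\widetilde F^\mu[\chi^{app}]=O(\ep^{n+5}),\qquad\widetilde F[\chi^{app}]=F[\psi^\ep]+O(\ep^{n+1}).
\end{equation}

Let $\chi^\ep=\chi^{app}+\phi$ be the solution of (\ref{system}) with the data of $\chi^{app}$. Cover $[0,T]\times\Si$ by finitely many coordinate patches, so small that in each of them $a_\al(\cdot,\psi_0)$ is within $d_*/2$ of its value at the center. Here $d_*$ is the constant of Lemma \ref{basic} for that center. Let $\{\vartheta_i\}$ be a subordinate partition of unity, and let $\cX_3$ now denote the sum of the norms $\cX_3$ of the functions $\vartheta_i\phi$.

Consider the largest time interval on which $\cX_3\leq\ep^{n+4}$. On it,
\begin{equation}\label{boot}
\sum_{|\al|\leq n}\|\pa^\al\phi\|_{H^3}\leq C\ep .
\end{equation}
Hence, for small $\ep$, the operator $\cL$ with coefficients $a_\al(\cdot,\chi^\ep)$ satisfies the hypotheses of Lemma \ref{basic} in each patch, with $\Lambda$ independent of $\ep$. As before, we extend it by cutting off $d_\al$.

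Subtract the equations for $\chi^\ep$ and $\chi^{app}$. In (\ref{structure}), the term $G_j$ carries the factor $\ep^j$ and contains at most $j$ derivatives. The mean value theorem therefore gives
\[
\cL\phi=\sum_{|\al|\leq n}b_\al\,(\ep\pa)^\al\phi+O(\ep^{n+5}),
\]
where the $b_\al$ are bounded in $H^3$ uniformly in $\ep$, by (\ref{boot}). The commutator $[\cL,\vartheta_i]\phi$ has the same form as the sum on the right. By (\ref{product}),
\[
\|\cL(\vartheta_i\phi)\|_{3,\ep}\leq C\big(\cX_3+\ep^{n+5}\big).
\]
Estimate (\ref{rough}) and Gronwall's inequality now yield $\cX_3\leq C\ep^{n+5}$, with $C$ independent of $\ep$.

For small $\ep$ this improves the assumed bound. By (\ref{boot}) and the continuation criterion, the solution exists on all of $[0,T]$ and obeys that bound. Sobolev's inequality gives $|(\ep\pa)^\al\phi|\leq C\ep^{-3/2}\cX_3\leq C\ep^{n+1}$ for $|\al|\leq n$. Since $\widetilde F[\chi]$ is a smooth function of the point, of $\ep$, and of the $(\ep\pa)^\al\chi$ with $|\al|\leq n$, both estimates of Theorem \ref{accuracy} follow from (\ref{app}). \qed

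\appendix

\section{Linear systems and products.}

We used the following classical result; see \cite[Chapter IV]{Taylor}.

\begin{theorem}\label{linear}
Let $\mathsf K(t,x,D_x)$ be a smooth family of matrix pseudodifferential operators of order one on $\RR^3$, with classical symbol independent of $x$ for large $|x|$, and with principal symbol $\mathsf K_1$. Suppose that there is a positive definite Hermitian matrix $\mathsf S(t,x,k)$, smooth for $k\neq0$, homogeneous of degree zero in $k$ and independent of $x$ for large $|x|$, such that $\mathsf S\mathsf K_1$ is skew-Hermitian. Then, for $U_0\in H^\infty$ and $f\in C^\infty([0,T];H^\infty)$, the problem $\pa_tU=\mathsf KU+f$, $U(0)=U_0$, has a unique solution in $C^\infty([0,T];H^\infty)$.
\end{theorem}

We also used that, for $s\geq2$, $|I|+|I'|\leq s$ and $0<\ep\leq1$,
\begin{equation}\label{product}
\big\|(\ep\pa_x)^If\,(\ep\pa_x)^{I'}w\big\|\leq C\|f\|_{H^s}\|w\|_{s,\ep}.
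\end{equation}
To see this, apply H\"older's and Sobolev's inequalities. If $|I|\leq s-2$, place the first factor in $L^\infty$. If $|I|=s-1$, place it in $L^6$, where its norm is at most $C\ep^{s-1}\|f\|_{H^s}$, and use $\|(\ep\pa_x)^{I'}w\|_{L^3}\leq C\ep^{-1/2}\|w\|_{2,\ep}$. If $|I|=s$, place it in $L^2$, where its norm is at most $\ep^s\|f\|_{H^s}$, and use $\|w\|_{L^\infty}\leq C\ep^{-3/2}\|w\|_{2,\ep}$.

\begin{thebibliography}{99}

\bibitem{Armas} J. Armas, \emph{Stable and causal frames for BDNK hydrodynamics}, arXiv:2610.28984.

\bibitem{BRSSS} R. Baier, P. Romatschke, D. T. Son, A. O. Starinets and M. A. Stephanov, \emph{Relativistic viscous hydrodynamics, conformal invariance, and holography}, JHEP 04 (2008), 100.

\bibitem{BDN1} F. S. Bemfica, M. M. Disconzi and J. Noronha, \emph{Causality and existence of solutions of relativistic viscous fluid dynamics with gravity}, Phys. Rev. D 98 (2018), 104064.

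\bibitem{BDN2} F. S. Bemfica, M. M. Disconzi and J. Noronha, \emph{First-order general-relativistic viscous fluid dynamics}, Phys. Rev. X 12 (2022), 021044.

\bibitem{BMR} S. Bhattacharyya, S. Mitra and S. Roy, \emph{Causality and stability in relativistic hydrodynamic theory -- a choice to be endured}, arXiv:2407.18997.

\bibitem{Bob} A. V. Bobylev, \emph{Instabilities in the Chapman-Enskog expansion and hyperbolic Burnett equations}, J. Stat. Phys. 124 (2006), 371--399.

\bibitem{BS} J. L. Bona and R. Smith, \emph{The initial-value problem for the Korteweg-de Vries equation}, Philos. Trans. Roy. Soc. London A 278 (1975), 555--601.

\bibitem{Diles} S. M. Diles et al., \emph{Third-order relativistic fluid dynamics at finite density in a general hydrodynamic frame}, arXiv:2311.01232.

\bibitem{D} M. M. Disconzi, \emph{On the well-posedness of relativistic viscous fluids}, Nonlinearity 27 (2014), 1915--1935.

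\bibitem{FHK} P. Figueras, A. Held and \'A. D. Kov\'acs, \emph{Well-posed initial value formulation of general effective field theories of gravity}, arXiv:2407.08775.

\bibitem{FS} H. Freist\"uhler and M. Sroczinski, \emph{Nonlinear stability of first-order relativistic viscous hydrodynamics}, arXiv:2406.00673.

\bibitem{FT} H. Freist\"uhler and B. Temple, \emph{Causal dissipation and shock profiles in the relativistic fluid dynamics of pure radiation}, Proc. Roy. Soc. A 470 (2014), 20140055.

\bibitem{Gav} L. Gavassino, \emph{Can we make sense of dissipation without causality?}, Phys. Rev. X 12 (2022), 041001.

\bibitem{GKR} L. Gavassino, \'A. D. Kov\'acs and H. S. Reall, \emph{The initial data of effective field theories of relativistic viscous fluids and gravity}, arXiv:2602.14541.

\bibitem{HSSW} M. P. Heller, A. Serantes, M. Spali\'nski and B. Withers, \emph{Stable evolution of relativistic hydrodynamics order-by-order in gradients}, arXiv:2511.08582.

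\bibitem{HL} W. A. Hiscock and L. Lindblom, \emph{Generic instabilities in first-order dissipative relativistic fluid theories}, Phys. Rev. D 31 (1985), 725--733.

\bibitem{HK} R. E. Hoult and P. Kovtun, \emph{Stable and causal relativistic Navier-Stokes equations}, JHEP 06 (2020), 067.

\bibitem{IS} W. Israel and J. M. Stewart, \emph{Transient relativistic thermodynamics and kinetic theory}, Ann. Phys. 118 (1979), 341--372.

\bibitem{K} P. Kovtun, \emph{First-order relativistic hydrodynamics is stable}, JHEP 10 (2019), 034.

\bibitem{Leray} J. Leray, \emph{Hyperbolic differential equations}, Institute for Advanced Study, Princeton, 1953.

\bibitem{Majda} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem{NSS} J. Noronha, M. Spali\'nski and E. Speranza, \emph{Transient relativistic fluid dynamics in a general hydrodynamic frame}, arXiv:2105.01034.

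\bibitem{Patel} T. Patel, H. V. Hirvonen, F. S. Bemfica, M. M. Disconzi, J. Noronha and J.-F. Paquet, \emph{Mathematical foundations and numerical simulations of BDNK hydrodynamics: from heavy-ion collisions to astrophysics}, arXiv:2611.09582.

\bibitem{RS} T. Ruggeri and A. Strumia, \emph{Main field and convex covariant density for quasi-linear hyperbolic systems. Relativistic fluid dynamics}, Ann. Inst. H. Poincar\'e A 34 (1981), 65--84.

\bibitem{SA} F. Schianchi and F. Abalos, \emph{A strongly hyperbolic viscous relativistic hydrodynamics theory with first-order charge current}, arXiv:2602.20254.

\bibitem{SK} Y. Shizuta and S. Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J. 14 (1985), 249--275.

\bibitem{S} M. Sroczinski, \emph{Global existence and decay of small solutions for quasi-linear second-order uniformly dissipative hyperbolic-hyperbolic systems}, arXiv:2301.01685.

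\bibitem{Taylor} M. E. Taylor, \emph{Pseudodifferential operators}, Princeton University Press, 1981.

\bibitem{W} J. C. Willems, \emph{Dissipative dynamical systems. II. Linear systems with quadratic supply rates}, Arch. Rational Mech. Anal. 45 (1972), 352--393.

\end{thebibliography}

\end{document}
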